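\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\title{Stable commutator length on surface homeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a homeomorphism isotopic to the identity of a closed
hyperbolic orientable surface $\Sigma$. Each non-contractible periodic
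orbit of $f$ determines a closed geodesic. We prove that $f$ has
positive stable commutator length in $\Homeo_0(\Sigma)$ if and only if
two of these geodesics, possibly equal, cross. When they do not, the
fragmentation norm of $f^n$ grows sublinearly. In particular, every
element that is loxodromic on the fine curve graph has positive stable
commutator length, and every homogeneous quasi-morphism vanishes on
the elements of zero entropy. The same criterion holds in
$\Diff^\infty_0(\Sigma)$.
\end{abstract}

\section{Introduction and statement of results}

Let $\Sigma$ be a closed orientable surface of genus at least two, and
let $G=\Homeo_0(\Sigma)$ be the group of homeomorphisms isotopic to the
identity. Every $g\in G$ is a product of homeomorphisms supported in
disks, and the least number of factors is the {\it fragmentation norm}
$\|g\|$. It is also a product of commutators, the least number being
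$\cl(g)$. The {\it stable commutator length} is
$$\scl(g)=\lim_{n\to\infty}\frac{\cl(g^n)}n.$$
A {\it homogeneous quasi-morphism} is a function $\varphi:G\to\R$ for
which $\varphi(gh)-\varphi(g)-\varphi(h)$ is bounded and
$\varphi(g^n)=n\varphi(g)$. By Bavard duality \cite{bavard,scl},
$\scl(g)>0$ exactly when some such $\varphi$ is nonzero on $g$.

We determine which homeomorphisms have positive $\scl$. There are
several reasons why $\scl(f)$ might vanish:
\begin{enumerate}[(a)]
\item $f$ is supported in a disk or an annulus,
\item more generally, $\|f^n\|=o(n)$,
\item a power of $f$ is conjugate to its inverse,
\item conjugates of $f$ accumulate on an element with $\scl=0$.
\end{enumerate}

For mapping class groups and their finite index subgroups the
corresponding problem was solved by Bestvina--Bromberg--Fujiwara
\cite{BBF}, in terms of the Nielsen--Thurston decomposition and the
chirality of its pieces. For $G$ it was unknown whether $\scl$ is ever
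positive until Bowden--Hensel--Webb \cite{BHW} constructed
quasi-morphisms from the action on the fine curve graph, answering a
question of Burago--Ivanov--Polterovich \cite{BIP}. The elements that
are loxodromic on this graph were characterized in \cite{BHMMW} for
the torus and by Guih\'eneuf--Militon \cite{GM} in higher genus.

Being loxodromic does not in itself produce a quasi-morphism, and it
is not necessary for positive $\scl$. Further examples with positive
$\scl$ were found by Choi \cite{choi}, and by Jia--Long \cite{JL},
whose examples preserve a proper subsurface. On the torus,
Hensel--Le Roux \cite{HL} gave a sufficient condition in terms of the
rotation set. Garc\'ia-Sassi--Guih\'eneuf--Lessa
\cite[\S1.1]{GGL} raised the problem of finding rotational criteria
for positive $\scl$ in higher genus.

Our answer involves only periodic orbits. Fix a hyperbolic metric,
write $\Sigma=\HH/\pi$, and let $\tilde f$ be the lift of $f$ that
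commutes with $\pi$. If $x$ has period $q$, then
$\tilde f^q(\tilde x)=\gamma\tilde x$ for some $\gamma\in\pi$. When
$\gamma\ne1$, its axis projects to a closed geodesic, the {\it geodesic
of $x$}. We say that $f$ has {\it crossing orbits} if there are two
periodic points, possibly equal, whose geodesics have a transverse
intersection. So $f$ has no crossing orbits exactly when the geodesics
of its periodic points form a multicurve, possibly empty.

\begin{thmA}[Theorem \ref{main}]
For $f\in\Homeo_0(\Sigma)$ the following are equivalent:
\begin{enumerate}[(1)]
\item $\scl(f)>0$,
\item $\lim\|f^n\|/n>0$,
\item $f$ has crossing orbits.
\end{enumerate}
\end{thmA}

Thus (b) accounts for all vanishing of $\scl$, and there is no
chirality condition. No regularity or invariant area form is assumed.
The following statements are proved along the way or are consequences.

\begin{thmB}
Let $f\in\Homeo_0(\Sigma)$.
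\begin{itemize}
\item If $f$ is loxodromic on the fine curve graph, then $\scl(f)>0$
(Theorem \ref{lox}).
\item If $\scl(f)=0$, then every conjugation-invariant norm grows
sublinearly on the powers of $f$. This applies to every $f$ of zero
topological entropy (Corollary \ref{entropy}).
\item If $f$ is a $C^\infty$ diffeomorphism, then its stable
commutator length in $\Diff_0^\infty(\Sigma)$ is positive if and only
if it has crossing orbits (Corollary \ref{smooth}).
\end{itemize}
\end{thmB}

The first item is the main step. Its model is the observation in
\cite{BBF} that pseudo-Anosov elements of a level subgroup are chiral,
because a reversing element would have finite order. We replace $f$ by
a limit of its conjugates in which every nontrivial continuum is
stretched without bound. If $\scl(f)=0$, approximate reversals of the
axis then converge to a homeomorphism generating a compact subgroup of
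$G$, and $G$ has no nontrivial compact subgroups. Two ideas here come
from earlier work. Collapsing dynamically bounded continua is due to
Garc\'ia-Sassi--Tal \cite{GT}; see also \cite{FHL}. The metric version
of weak proper discontinuity is due to Choi \cite{choi} and
Hensel--Le Roux \cite{HL}. We prove the forms of both that we need.

To handle crossing orbits that do not fill $\Sigma$, we lift to an
infinite cover and compactify its ends. This takes the place of the
projection complexes of \cite{BBF,JL}, and it works for a pair of
pants as well. When there are no crossing orbits, we fragment $f^n$
along a pants decomposition that the dynamics rarely crosses. That
part relies on the ergodic theory of \cite{GGL}. We do not treat other
isotopy classes, and Theorem A has no direct analogue on the torus
(Section \ref{s:torus}).

{\it Convention.} We identify $g\in G$ with its lift commuting with
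$\pi$. The hyperbolic distance is $\dist$, and
$|g|=\max_{p\in\HH}\dist(p,gp)$. The group $G$ has the uniform
topology. A {\it curve} is a non-contractible simple closed curve, not
assumed smooth and not taken up to isotopy. A {\it continuum} is a
nonempty compact connected set.

\section{Review}

\subsection{scl and fragmentation}

Call $g\in G$ {\it elementary} if it is supported in an embedded disk
or an embedded essential annulus. A homeomorphism supported in finitely
many disjoint disks is supported in a single disk.

\begin{prop}\label{frag}
There is $c_0=c_0(\Sigma)\geq1$ such that:
\begin{enumerate}[(i)]
\item $\cl(g)\le\|g\|<\infty$ for all $g\in G$,
\item $\|g\|\le c_0$ for all $g$ in some neighborhood of the identity,
\item $\|g\|\le c_0$ if $g$ is elementary,
\item every conjugation-invariant norm on $G$ is bounded by a multiple
of $\|\cdot\|$,
\item $\scl$ is continuous.
\end{enumerate}
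\end{prop}

\begin{proof}
Items (i) and (ii) follow from fragmentation \cite{EK} and the fact
that a homeomorphism supported in a disk is a commutator
\cite{anderson}.

For (iii) and (iv) we use \cite[Theorem 2.2]{BIP}: if the subgroups
$v^iHv^{-i}$, $i\geq0$, commute pairwise, then $\nu\le14\nu(v)$ on
$[H,H]$ for every conjugation-invariant norm $\nu$. Let $H$ be the
perfect group of homeomorphisms that are compactly isotopic to the
identity in an open disk or annulus, and let $v$ have iterates that
move this region to disjoint regions. Every elementary element lies in
such an $H$, since Dehn twists have infinite order. All disks are
equivalent under $G$. There are finitely many annuli up to
homeomorphisms of $\Sigma$, and these preserve $\|\cdot\|$.

For (v), fix $n$. If $g$ is close to $f$, then
$\cl(f^{-n}g^n)\le c_0$ by (ii). Since
$\scl(uv)\le\scl(u)+\scl(v)+\frac12$, we get
$|\scl(f)-\scl(g)|\le(c_0+1)/n$.
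\end{proof}

\subsection{The fine curve graph}

The {\it fine curve graph} $X$ has the curves of $\Sigma$ as vertices,
two being adjacent if they are disjoint. It is connected and Gromov
hyperbolic \cite{BHW,BHMMW}. Write $d$ for its metric, and fix a simple
closed geodesic $a$ as base vertex. An element $F\in G$ is {\it
loxodromic} if $\tau(F)=\lim d(a,F^na)/n$ is positive. In that case
the vertices $a_k=F^ka$ form a quasi-geodesic and
$$d(a_j,a_k)=\tau(F)|j-k|+O(1).$$
This has the following consequence.
\begin{quote}
$(*)$ Suppose an isometry $h$ carries the $a_k$, for $k$ in an
interval, into a fixed neighborhood of this quasi-geodesic with the
orientation reversed. Then there is $m\in\Z$ such that
$d(ha_k,a_{m-k})$ is bounded on the interval, with a bound that does
not depend on $h$ or on the interval.
\end{quote}
For $r\geq0$ and $n\le\infty$ put
$$E(r,n)=\{h\in G\mid d(ha_k,a_{-k})\le r\text{ whenever }|k|\le n\}.$$

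\begin{prop}[{\cite[Proposition 5]{BF}}]\label{bf}
If $F$ is loxodromic and $\scl(F)=0$, then there is $r$ such that
$E(r,n)\ne\emptyset$ for all finite $n$.
\end{prop}

Indeed, Bestvina and Fujiwara construct a quasi-morphism that is
unbounded on the powers of $F$, unless arbitrarily long segments of
its quasi-axis can be translated into a fixed neighborhood of the
quasi-axis with the orientation reversed. Composing these translations
with powers of $F$ and using $(*)$ gives the stated form.

\subsection{Plane topology}

We use two classical theorems. The first is Moore's theorem, in the
form given in \cite[\S25]{daverman}. Suppose a closed equivalence
relation on $\Sigma$ has cellular classes, meaning that each class is
a nested intersection of closed disks, each in the interior of the
previous one. Then the quotient is homeomorphic to $\Sigma$, and the
quotient map is a uniform limit of homeomorphisms. A continuum in the
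plane with connected complement is cellular.

The second is Ker\'ekj\'art\'o's theorem: a compact group of
orientation-preserving homeomorphisms of $S^2$ is conjugate into
$SO(3)$ \cite{kolev}. It has a well-known consequence.

\begin{lemma}\label{compact}
$G$ has no nontrivial compact subgroup.
\end{lemma}

\begin{proof}
A compact subgroup acts continuously on the sphere
$\HH\cup\{\infty\}$, fixing $\infty$. A nontrivial element would be
conjugate to a rotation, so it would have exactly one fixed point in
$\HH$. But its fixed set is $\pi$-invariant.
\end{proof}

\subsection{Tracking geodesics}

Let $f\in G$ and let $\mu$ be an ergodic invariant probability measure
on $\Sigma$. By Kingman's theorem, $\dist(\tilde x,f^n\tilde x)/n$
converges for $\mu$-almost every $x$ to a constant
$\vartheta_\mu\le|f|$.

\begin{thm}[Garc\'ia-Sassi--Guih\'eneuf--Lessa \cite{GGL}]\label{ggl}
To each ergodic $\mu$ with $\vartheta_\mu>0$ is associated a closed
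set $\Lambda_\mu$ of complete geodesics of $\Sigma$, with the following
properties.
\begin{enumerate}[(i)]
\item For $\mu$-almost every $x$ and each lift $\tilde x$, there is a
unit speed lift $\ell$ of a geodesic in $\Lambda_\mu$ with
$\dist(f^n\tilde x,\ell(n\vartheta_\mu))=o(n)$.
\item If a geodesic in $\Lambda_\mu$ meets a geodesic in
$\Lambda_{\mu'}$ transversely, where $\mu=\mu'$ is allowed, then $f$
has crossing orbits.
\end{enumerate}
\end{thm}

Part (i) is Theorems B and C of \cite{GGL}. Part (ii) follows from
their Theorem E, in the refined form used there to prove Theorem F,
which approximates the crossing geodesics by geodesics of periodic
points. It rests on the forcing theory of Le Calvez--Tal \cite{LT}. We
use Theorem \ref{ggl} only for the implication (2)$\Rightarrow$(3) of
Theorem A.

\section{Construction of quasi-morphisms}

The goal of this section is the following theorem.

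\begin{thm}\label{lox}
If $F\in G$ is loxodromic on $X$, then $\scl(F)>0$.
\end{thm}

\subsection{Removing bigons}

Let $A$ be a smooth multicurve, and let $T_A$ be the tree dual to its
preimage in $\HH$. A path in $\HH$ transverse to this preimage
determines a walk in $T_A$. The next lemma is a version of the
crossing number estimates in \cite{BHMMW,GM}.

\begin{lemma}\label{bigons}
Let $B$ be a smooth closed $1$-submanifold transverse to $A$, each
component of which is contractible or isotopic to a component of $A$.
Suppose each component of the preimage of $B$ visits a subtree of
$T_A$ of diameter at most $D$. Then there is $u\in G$ with
$u(A)\cap B=\emptyset$, with $\|u\|\le2D$, and with $d(c,uc)\le4D$ for
each component $c$ of $A$.
\end{lemma}

\begin{proof}
Orient $A$. A {\it bigon} is a component of $B-A$ whose lifts have both
ends on the same lift of $A$. It lies either on the left or on the
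right. A lift of a bigon, together with a segment of that lift of $A$,
bounds a disk that meets the preimage of $A$ only in this segment. Any
two such disks on the left are nested or disjoint, and none contains a
nontrivial translate of itself. So they project to embedded disks in
$\Sigma$ that are nested or disjoint.

The {\it left move} pushes $A$ across the maximal ones. It is realized
by a homeomorphism of norm at most $1$. It moves each component of $A$
a distance at most $2$ in $X$, since a thin parallel copy on the right
misses both the old and the new curve. It deletes from each walk the
backtracks given by left bigons, and adds no new steps. The right move
is defined in the same way.

Every visit to a leaf of the visited subtree is a backtrack. So a left
move followed by a right move removes all the leaves, unless the walk
becomes constant. After $D$ such rounds all walks are constant.
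\end{proof}

\begin{lemma}\label{size}
For every $R$ there is $r=r(R)$ with the following property. Let
$\sigma\subset\HH$ be an arc of diameter at most $R$ that projects
injectively to $\Sigma$, except that its endpoints may be identified.
Then some curve within distance $r$ of $a$ misses the projection of
$\sigma$. In particular, $d(a,ga)$ is bounded in terms of $|g|$.
\end{lemma}

\begin{proof}
If the projection is an arc, let $B$ be the boundary of a thin smooth
disk around it, transverse to $a$. A lift of $B$ has diameter at most
$R+1$, so it meets a bounded number of lifts of $a$. Apply Lemma
\ref{bigons} with $A=a$. The curve $ua$ misses $B$, hence also the
disk.

Otherwise $\sigma$ joins some $p$ to $\gamma p$, and its projection is
a curve $z$. The geodesic $A$ isotopic to $z$ has length at most $R$,
so there are finitely many possibilities for it. The distance from $p$
to the axis of $\gamma$ is bounded in terms of $R$, since the
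translation length of $\gamma$ is at least the systole. So the lift
$\bigcup_k\gamma^k\sigma$ of $z$ stays a bounded distance from that
axis. Apply Lemma \ref{bigons} to $A$ and a smooth parallel copy $B$ of
$z$, close to $z$ and disjoint from it. This bounds $d(a,B)$.

For the last statement take $z=ga$.
\end{proof}

\subsection{Curves that miss a disk}

Let $D\subset\Sigma$ be a closed disk, and let $Q(D)\subset X$ be the
set of curves disjoint from it. A {\it $D$-loop} is a set of one of the
following two kinds:
\begin{itemize}
\item $D\cup x$ with $x\in Q(D)$,
\item $D\cup\ell$, where $\ell$ is an arc that meets $D$ exactly in its
endpoints, is embedded except that these may coincide, and lifts to an
arc joining two different lifts of $D$.
\end{itemize}
Every $D$-loop contains a curve. For every curve $x$, the set $D\cup x$
contains a $D$-loop: if $x$ meets $D$, follow a lift of $x$ from one
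lift of $D$ to the next different one.

Suppose $Y,Y'$ are $D$-loops that are disjoint outside $D$. Then
$H^1(Y\cup Y')$ has rank at most $2$, while $H^1(\Sigma)$ has rank at
least $4$. By duality, the complement of $Y\cup Y'$ contains a
homologically nontrivial loop, and hence a curve. In particular, a
curve in $Y$ and a curve in $Y'$ are at distance at most $2$.

The next proof follows the argument that subsurface projections are
Lipschitz \cite{MM2}.

\begin{lemma}\label{disk}
\begin{enumerate}[(i)]
\item $Q(D)$ is quasi-convex in $X$, with a constant independent of $D$.
\item Let $x\in Q(D)$, let $x'$ be any curve, and let $Y$ be a $D$-loop
with $Y-D$ disjoint from $x'$. Then every curve in $Y$ is within
$2d(x,x')+2$ of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=x_0,\dots,x_n=x'$ be a geodesic, and choose $D$-loops
$Y_i\subset D\cup x_i$. Consecutive members of the sequence
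$Y_0,\dots,Y_n,Y$ are disjoint outside $D$. This gives (ii).

For (i), suppose also that $x'\in Q(D)$. Choose a curve $z_i$ disjoint
from $Y_{i-1}\cup Y_i$ for $1\le i\le n$. The sequence
$x,z_1,\dots,z_n,x'$ lies in $Q(D)$ and has $n+1$ steps, each of length
at most $2$. Consequently the shortest such sequences in $Q(D)$ are
uniform quasi-geodesics in $X$, and the Morse lemma applies.
\end{proof}

Given curves $x,y$, choose curves $x^+$ disjoint from $x$ and $y^+$
disjoint from $y$. Cover $\Sigma$ by finitely many small round disks
$D_i$, each of which misses one of $x,x^+$ and one of $y,y^+$. We call
such a cover {\it adapted} to $x,y$.

\begin{lemma}\label{regions}
Suppose $d(x,y)>4r+10$. There is $C$ such that whenever
$d(x,x')\le r$ and $d(y,y')\le r$, every component of the preimage of
$\Sigma-(x'\cup y')$ has diameter at most $C$.
\end{lemma}

\begin{proof}
Let $\{D_i\}$ be adapted to $x,y$, and let $U$ be such a component.
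Since $d(x',y')>2$, no curve misses both $x'$ and $y'$. So $U$ projects
injectively to $\Sigma$.

If $U$ met two lifts of some $D_i$, there would be a $D_i$-loop
$D_i\cup\ell$ with $\ell$ disjoint from $x'\cup y'$. By Lemma
\ref{disk}(ii), a curve in this loop would be within $2r+5$ of both $x$
and $y$, a contradiction. So $U$ meets at most one lift of each $D_i$,
and $\diam U\le\sum_i\diam D_i$.
\end{proof}

This gives the metric form of weak proper discontinuity that we need;
compare \cite{choi,HL}.

\begin{cor}\label{wpd}
Suppose $d(x,y)>4r+14$. Then $|u|$ is bounded on the set of $u\in G$
with $d(ux,y)\le r$ and $d(uy,x)\le r$.
\end{cor}

\begin{proof}
Let $\{D_i\}$ be adapted to $x,y$. Each $u(D_i)$ misses a curve within
$r+1$ of $x$ and a curve within $r+1$ of $y$. By Lemma \ref{regions},
its lifts have diameter bounded independently of $u$. It follows that
$$\dist(up,\gamma up)=\dist(up,u\gamma p)$$
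is uniformly bounded for $p$ in a compact fundamental domain and
$\gamma$ in a finite generating set of $\pi$. The points of $\HH$ moved
a bounded distance by all these generators form a bounded set. So $up$
stays in a bounded set.
\end{proof}

\subsection{Tight homeomorphisms}

Let $F\in G$. A continuum $K\subset\HH$ is {\it $F$-bounded} if
$\sup_{k\in\Z}\diam F^kK<\infty$. We call $F$ {\it tight} if every
$F$-bounded continuum is a point. This is a large scale form of Kato's
continuum-wise expansiveness \cite{kato}.

\begin{lemma}\label{uniform}
If $F$ is loxodromic, there is $C_0$ such that every $F$-bounded
continuum has diameter at most $C_0$.
\end{lemma}

\begin{proof}
Put $a_k=F^ka$. By hyperbolicity and Lemma \ref{disk}(i), there is
$r_1$ with the following property. Given $r$ and $N$, if $n$ is large
enough and $Q(D)$ comes within $r$ of both $a_{-n}$ and $a_n$, then
$Q(D)$ comes within $r_1$ of both $a_{-N}$ and $a_N$. Fix $N$ with
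$d(a_{-N},a_N)>4r_1+10$. Let $C_0$ be the constant of Lemma
\ref{regions} for $a_{-N},a_N$ and $r_1$.

Suppose $\diam F^kK\le R$ for all $k$, and let $p\ne p'$ be points of
$K$. Let $r=r(R+1)$ be as in Lemma \ref{size}. Take $n$ large enough
for the property above, and such that $d(a_{-n},a_n)>2r+2$. Join $p$ to
$p'$ by an arc $\sigma$ so close to $K$ that
$\diam F^{\pm n}\sigma\le R+1$.

We claim that $\sigma$ projects injectively to $\Sigma$. If not, a
minimal subarc with distinct endpoints in the same $\pi$-orbit projects
to a curve $z$. By Lemma \ref{size}, both $F^nz$ and $F^{-n}z$ are
within $r+1$ of $a$. This contradicts the choice of $n$.

Now Lemma \ref{size}, applied to $F^{\pm n}\sigma$, gives curves within
$r$ of $a_{-n}$ and of $a_n$ that miss the projection of $\sigma$. They
also miss a thin disk $D$ around it. Hence $D$ misses curves within
$r_1$ of $a_{-N}$ and of $a_N$. Lemma \ref{regions} gives
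$\dist(p,p')\le C_0$.
\end{proof}

\begin{prop}\label{tight}
If $F$ is loxodromic, there is a tight loxodromic $\hat F\in G$ with
$\scl(\hat F)=\scl(F)$.
\end{prop}

\begin{proof}
Declare two points of $\HH$ equivalent if they lie in a common
$F$-bounded continuum. The union of two intersecting $F$-bounded
continua is $F$-bounded, so this is an equivalence relation. It is
invariant under $F$ and $\pi$.

By Lemma \ref{uniform}, each class is a connected set of diameter at
most $C_0$, and so are its iterates. Its closure is therefore an
$F$-bounded continuum, so the class is itself a continuum. A Hausdorff
limit of classes is $F$-bounded, so the relation is closed. Adding the
bounded complementary components to a class does not increase the
diameter of any iterate, so classes have connected complement. No
nontrivial element of $\pi$ preserves a compact set, so each class is
disjoint from its translates.

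The classes therefore project to the classes of a closed equivalence
relation on $\Sigma$, and these are cellular. By Moore's theorem, the
quotient map can be identified with a uniform limit
$q:\Sigma\to\Sigma$ of homeomorphisms $q_j$. After composing with a
fixed homeomorphism, we may take $q_j\in G$. Then $q$ has a lift to
$\HH$, still written $q$, that commutes with $\pi$, is at bounded
distance from the identity, and has the classes as point preimages.

Let $\hat F$ be the homeomorphism with $\hat Fq=qF$. Both $q_jF$ and
$\hat Fq_j$ converge uniformly to $qF$, so $q_jFq_j^{-1}\to\hat F$. In
particular $\hat F\in G$, and $\scl(\hat F)=\scl(F)$ by Proposition
\ref{frag}(v).

For fixed $n$ and large $j$ we have $\hat F^n=q_jF^nq_j^{-1}e$ with
$|e|\le1$. By Lemma \ref{size},
$$d(a,\hat F^na)\geq d(a,q_jF^nq_j^{-1}a)-O(1)\geq n\tau(F)-O(1),$$
with an error independent of $n$. So $\hat F$ is loxodromic.

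Finally, let $K$ be an $\hat F$-bounded continuum. Since $q$ is proper
with connected point preimages, $q^{-1}K$ is a continuum. It is
$F$-bounded because $q$ is at bounded distance from the identity. So it
lies in a single class, and $K$ is a point.
\end{proof}

\subsection{There are no flips}

In this subsection $F$ is tight and loxodromic, $a_k=F^ka$, and the
sets $E(r,n)$ refer to $F$.

\begin{lemma}\label{limit}
Fix $r$. Every sequence $h_n\in E(r,n)$ has a subsequence that
converges in $G$, and the limit lies in $E(r',\infty)$ for some $r'$.
In particular, $E(r,\infty)$ has compact closure.
\end{lemma}

\begin{proof}
Choose $N$ with $d(a_{-N},a_N)>4r+14$. If $|k|\le n-N$, then
$F^kh_nF^k$ sends $a_{\pm N}$ to within $r$ of $a_{\mp N}$. By
Corollary \ref{wpd} there is $C$ such that
\begin{equation}\label{eq:bounded}
|F^kh_nF^k|\le C\qquad\text{whenever }|k|\le n-N.
\end{equation}
In particular $|h_n|\le C$ for $n\geq N$.

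We show that the $h_n$ are equicontinuous. Let $\epsilon>0$. There is
$m$ such that every continuum $K$ with $\diam F^kK\le2C+1$ for all
$|k|\le m$ has diameter less than $\epsilon$. Otherwise we could
translate counterexamples into a compact set and take a Hausdorff
limit, contradicting tightness. Next choose $\eta>0$ so that every
geodesic segment $J$ of length less than $\eta$ has $\diam F^kJ\le1$
for $|k|\le m$. If $n\geq m+N$ and $|k|\le m$, then
$$F^k(h_nJ)=(F^kh_nF^k)(F^{-k}J)$$
has diameter at most $2C+1$. Hence $\diam h_nJ<\epsilon$. The finitely
many remaining $h_n$ are uniformly continuous.

Taking inverses in \eqref{eq:bounded} gives the same inequality for
$h_n^{-1}$, so these are equicontinuous too. By Arzel\`a--Ascoli, a
subsequence converges to some $h\in G$. We have $|F^khF^k|\le C$ for
all $k$. By Lemma \ref{size}, $d(a_{-k},ha_k)=d(a,F^khF^ka)$ is
bounded.
\end{proof}

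\begin{lemma}\label{noflip}
$E(r,\infty)$ is empty for every $r$.
\end{lemma}

\begin{proof}
Suppose $h\in E(r,\infty)$. For odd $j$, the isometry $h^j$ exchanges
the two ends of the quasi-geodesic $(a_k)$. By the Morse lemma and
$(*)$, there are $m_j\in\Z$ and a constant $r_0$ independent of $j$
such that
$$d(h^ja_k,a_{m_j-k})\le r_0\qquad\text{for all }k.$$
Writing $h^{j+1}$ as $hh^j$ and as $h^jh$, we see that $h^{j+1}a_0$ is
within $r+r_0$ of both $a_{-m_j}$ and $a_{m_j}$. So the $m_j$ are
bounded, and all odd powers of $h$ lie in one set $E(r'',\infty)$.

By Lemma \ref{limit}, the group generated by $h$ has compact closure.
Then $h=1$ by Lemma \ref{compact}, which is absurd because
$d(a_k,a_{-k})$ is unbounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lox}]
By Proposition \ref{tight} we may assume that $F$ is tight. If
$\scl(F)=0$, Proposition \ref{bf} gives $r$ and elements
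$h_n\in E(r,n)$. Lemma \ref{limit} then produces an element of some
$E(r',\infty)$, contradicting Lemma \ref{noflip}.
\end{proof}

\section{Stable commutator length on $\Homeo_0(\Sigma)$}

\begin{thm}\label{main}
For $f\in G$ the following are equivalent: {\rm(1)} $\scl(f)>0$;
{\rm(2)} $\lim\|f^n\|/n>0$; {\rm(3)} $f$ has crossing orbits.
\end{thm}

The implication (1)$\Rightarrow$(2) is Proposition \ref{frag}(i). We
prove (3)$\Rightarrow$(1) in Section \ref{s:cross} and
(2)$\Rightarrow$(3) in Section \ref{s:sublinear}.

\subsection{Crossing orbits}\label{s:cross}

\begin{prop}\label{cross}
Suppose $f$ has crossing orbits. Then there are a closed orientable
surface $S$ of genus at least two and a homomorphism
$\rho:G\to\Homeo_0(S)$ such that $\rho(f)$ is loxodromic on the fine
curve graph of $S$.
\end{prop}

Homomorphisms do not increase $\scl$. So this proposition and Theorem
\ref{lox}, applied to $S$, give (3)$\Rightarrow$(1).

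\begin{proof}
Take either one periodic point with a non-simple geodesic, or two
periodic points with distinct geodesics that cross. The union of these
geodesics is a connected graph. Let $H<\pi$ be the image of its
fundamental group, and put $M=\HH/H$. The graph lifts to $M$ and
carries $\pi_1(M)$, and each of its geodesics has a transverse
intersection there. So the geodesics are non-peripheral, and every
non-peripheral curve in $M$ crosses one of them.

Every element of $G$ commutes with $H$ and so acts on $M$. We can
choose lifts $\tilde x_i$ of the periodic points and a power $g$ of $f$
so that $g\tilde x_i=\gamma_i\tilde x_i$, where $\gamma_i\in H$
represents a multiple of the corresponding geodesic in $M$. Their
images form a set $Z\subset M$ of one or two fixed points of $g$.

\medskip
{\bf Claim.} The mapping class of $g$ on $M-Z$ is pseudo-Anosov.

\smallskip
{\it Proof of Claim.} For one point this is Kra's theorem \cite{kra},
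and the following argument covers both cases. If the claim fails, some
power $g^k$ can be isotoped rel $Z$ to preserve an essential
non-peripheral simple closed curve $c$ of $M-Z$.

If $c$ bounds a disk in $M$, the disk contains two points of $Z$. Then
$\gamma_1^k$ and $\gamma_2^k$ are conjugate, although the geodesics are
distinct. So $c$ is non-contractible in $M$. The lift of our map that
commutes with $H$ then preserves each lift of $c$ and each
complementary region. Hence $\gamma_i^k$ stabilizes the region
containing $\tilde x_i$. If $c$ is non-peripheral in $M$, it follows
that $c$ crosses none of the geodesics. If $c$ is peripheral in $M$,
the annulus it cuts off contains a point of $Z$, and the corresponding
$\gamma_i$ is peripheral. Both are impossible, which proves the claim.

\medskip
Choose $H'<H$ of finite index such that $M'=\HH/H'$ has genus at least
two. Let $S$ be the closed surface obtained by adding a point to each
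end of $M'$. Elements of $G$, and isotopies in $G$, act on $M'$ and
extend to $S$. This defines $\rho:G\to\Homeo_0(S)$.

Let $Z'\subset S$ consist of the added points and the preimage of $Z$.
A lift of a pseudo-Anosov class to a finite cover is pseudo-Anosov, so
$\rho(g)$ is pseudo-Anosov on $S-Z'$. It is therefore loxodromic on the
ordinary curve graph of $S-Z'$ \cite[Proposition 4.6]{MM}. As in
\cite{BHW}, a path in the fine curve graph of $S$ whose endpoints miss
$Z'$ can be perturbed to miss $Z'$, and then gives a path in that curve
graph. So $\rho(g)$, and with it $\rho(f)$, is loxodromic on the fine
curve graph of $S$.
\end{proof}

\subsection{Cutting along a pants decomposition}

For a $\pi$-invariant pseudo-metric $m$ on $\HH$ that is bounded by a
multiple of $\dist$, write
$$|g|_m=\max_{p\in\HH}m(p,gp).$$

Let $A$ be a geodesic pants decomposition of $\Sigma$, and let $N$ be a
thin closed collar of $A$. The {\it pants} of $A$ are the closures of
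the components of $\Sigma-N$. Let $t_A:\HH\to T_A$ be an equivariant
Lipschitz map that sends lifts of pants to vertices, lifts of collars
onto edges, and lifts of $A$ to midpoints. Let $m_A$ be the pullback of
the metric of $T_A$ by $t_A$.

For a pair of pants $P$ of $A$, put $M_P=\HH/\pi_1(P)$. Adding the
three circles at infinity gives a compact pair of pants $\bar M_P$. It
is the union of a copy of $P$ and three annuli, so the inclusion of $P$
extends to an embedding $\bar M_P\to\Sigma$. We fix one. Each $g\in G$
acts on $M_P$. Since $|g|<\infty$, this action extends by the identity
to $\partial\bar M_P$, and then by the identity to the rest of
$\Sigma$. The same is true of isotopies. We obtain a homomorphism
$$\psi_P:G\to G.$$

Suppose $g$ is isotopic to the identity by an isotopy supported in one
of the pants $P'$. The lifted isotopy preserves $P\subset\bar M_P$ and
each of the three annuli. Hence
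\begin{equation}\label{eq:psi}
\psi_P(g)=gw\ \text{ if }P'=P,\qquad\psi_P(g)=w\ \text{ if }P'\ne P,
\end{equation}
where $w$ is a product of three elementary elements, one supported in
each annulus. Any element supported in a disk is conjugate to one
supported in a disk inside $P$. Therefore
\begin{equation}\label{eq:lip}
\|\psi_P(g)\|\le(1+3c_0)\|g\|\qquad\text{for all }g\in G.
\end{equation}

\begin{lemma}\label{cut}
There is $c_1=c_1(\Sigma)$, independent of $A$, such that for all
$g\in G$
$$\|g\|\le c_1(1+|g|_{m_A})+\sum_P\|\psi_P(g)\|.$$
\end{lemma}

\begin{proof}
Replace $g$ by a nearby diffeomorphism for which $g(A)$ is transverse
to $A$. By Proposition \ref{frag}(ii) and \eqref{eq:lip}, this changes
each term by a bounded amount. A lift of a component of $g(A)$ visits a
subtree of $T_A$ of diameter at most $2|g|_{m_A}+1$. Lemma
\ref{bigons} gives $u$ with $\|u\|\le4|g|_{m_A}+2$ such that
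$u^{-1}g(A)$ is disjoint from $A$.

Each component $c$ of $A$ now cobounds an annulus with its image, and
these annuli are pairwise disjoint. Composing on either side with a
bounded number of elementary elements, we arrange first that $A$ is
fixed pointwise and then that $N$ is. The resulting map is isotopic to
the identity. So on each pair of pants it is isotopic rel boundary to a
product of boundary twists, and the twists on the two sides of each $c$
cancel. One more elementary element for each $c$ removes them. Thus
$$g=u_1g_0u_2,\qquad g_0=\prod_Pg_P,$$
where $g_P$ is isotopic to the identity with support in $P$, and
$\|u_1\|+\|u_2\|$ is at most a multiple of $1+|g|_{m_A}$ depending only
on $\Sigma$.

By \eqref{eq:psi}, $g_P$ differs from $\psi_P(g_0)$ by three elementary
elements. By \eqref{eq:lip},
$$\|g_P\|\le3c_0+\|\psi_P(g)\|+(1+3c_0)(\|u_1\|+\|u_2\|).$$
Summing over $P$ proves the lemma.
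\end{proof}

\subsection{A pair of pants}

We next bound $\|\psi_P(g)\|$ by a quantity that ignores winding around
the boundary components of $P$.

Let $s_1,s_2,s_3$ be the {\it seams} of $M_P$: the complete geodesics
extending the common perpendiculars of its three simple closed
geodesics. They cut $\bar M_P$ into two hexagons, and cutting along any
one of them gives an annulus. Let $T$ be the trivalent tree dual to
their preimage in $\HH$, and give the color $i$ to the edges dual to
lifts of $s_i$.

Form a graph $T^*$ from $T$ by adding a cone vertex for each
two-colored line, joined to the vertices of that line by edges of
length $\frac12$. The distance in $T^*$ between two vertices of $T$ is
the least number of two-colored paths whose concatenation is the
geodesic between them in $T$. Choose a $\pi_1(P)$-equivariant Lipschitz
map $t_P:\HH\to T\subset T^*$ that sends each lifted hexagon to within
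$\frac12$ of its vertex. Put
$$m_P(p,p')=\sup_{\gamma\in\pi}d_{T^*}(t_P(\gamma p),t_P(\gamma p')).$$
This is a $\pi$-invariant pseudo-metric bounded by a multiple of
$\dist$.

\begin{lemma}\label{pants}
There is $c_2=c_2(\Sigma)$ such that
$\|\psi_P(g)\|\le c_2(1+|g|_{m_P})$ for all $g\in G$.
\end{lemma}

\begin{proof}
As before, we may assume that $g$ is a diffeomorphism. We work in
$\bar M_P$, regarded as a subsurface of $\Sigma$. Let $b$ be a proper
arc in one hexagon, parallel to $s_1$ and disjoint from the seams,
chosen so that $g(b)$ is transverse to the seams. Near its ends $g(b)$
misses them, so there are finitely many intersections.

A lift of $g(b)$ gives a finite walk in $T$ that starts and ends at the
vertex $v_0$ containing the corresponding lift of $b$. Call
$d_{T^*}(v_0,v)$ the {\it height} of a vertex $v$. All visited vertices
have height at most $|g|_{m_P}+1$.

Define {\it move $k$} as follows: repeatedly push the arc across bigons
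that lie in a hexagon and are based on one of the two seams other than
$s_k$, until none remain. The whole move is supported in the annulus
$\bar M_P-s_k$, so it is elementary. It adds no visited vertices, and
afterwards the walk has no backtrack along an edge of color other than
$k$.

\medskip
{\bf Claim.} If the maximal visited height is $n\geq1$, then after
moves $1,2,3$ it is less than $n$.

\smallskip
{\it Proof of Claim.} Consider an edge pointing away from $v_0$, from a
vertex of height $n-1$ to a vertex $v$ of height $n$. Let $i$ be its
color and let $j,k$ be the other colors. A vertex beyond $v$ has height
$n$ only if the path to it that begins with this edge is two-colored.
So the visited vertices beyond $v$ lie on the two rays from $v$ with
colors $j,i,j,i,\dots$ and $k,i,k,i,\dots$.

If the walk enters the first ray, the farthest vertex it visits there
gives a backtrack of color $i$ or $j$. So after move $k$ it does not
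enter this ray. Similarly, after move $j$ it does not enter the second.
After the later of these two moves, a visit to $v$ would be a backtrack
of color $i$, and there is none. This proves the claim.

\medskip
So there is a product $u$ of at most $3(|g|_{m_P}+1)$ elementary
elements such that $u\psi_P(g)$ sends $b$, and a thin strip around it,
into the hexagon containing $b$. By the Schoenflies theorem, we can
compose with a homeomorphism supported in that hexagon to make the map
the identity on the strip. The result is supported in the complementary
annulus, so it is elementary.
\end{proof}

\begin{lemma}\label{simple}
If $\ell\subset\HH$ projects to a geodesic of $\Sigma$ with no
transverse self-intersection, then $m_P$ is bounded on $\ell\times\ell$.
\end{lemma}

\begin{proof}
Every $\pi$-translate of $\ell$ projects to a simple geodesic in $M_P$.
It suffices to show that the walk in $T$ of such a geodesic is a
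concatenation of a uniformly bounded number of two-colored paths. This
is clear for the seams and for the three simple closed geodesics.

In the remaining case, let $\alpha$ be a compact segment with endpoints
on the seams. The seams cut it into disjoint arcs, each joining two
different seams in one hexagon. Say that an arc has type $k$ if it
misses $s_k$, and let $n_k^+$ and $n_k^-$ count the arcs of type $k$ in
the two hexagons. For $\{i,j,k\}=\{1,2,3\}$, both $n_j^++n_k^+$ and
$n_j^-+n_k^-$ count the points of $\alpha\cap s_i$, up to the two
endpoints of $\alpha$. Solving these three relations gives
$|n_k^+-n_k^-|\le3$ for each $k$.

On either side of $s_i$, the arcs of type $j$ and those of type $k$ end
on complementary intervals of $s_i$, which occur in the same order on
both sides. So $\alpha$ changes type at a uniformly bounded number of
points. Between these points its walk is two-colored.
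\end{proof}

\subsection{Sublinear fragmentation}\label{s:sublinear}

Assume that $f$ has no crossing orbits. By Theorem \ref{ggl}(ii), the
closure of the union of the sets $\Lambda_\mu$ is a geodesic lamination
$\Lambda$, possibly empty. For a pseudo-metric $m$ as above, let
$$\kappa(m)=\sup_\ell\ \limsup_{t\to\infty}\frac{m(\ell(0),\ell(t))}t,$$
where $\ell$ ranges over unit speed lifts of leaves of $\Lambda$. Put
$\kappa(m)=0$ if $\Lambda$ is empty.

\begin{lemma}\label{ergodic}
$\lim_n|f^n|_m/n\le|f|\,\kappa(m)$.
\end{lemma}

\begin{proof}
The functions $x\mapsto m(\tilde x,f^n\tilde x)$ are continuous on
$\Sigma$ and form a subadditive cocycle over $f$. By the semi-uniform
subadditive ergodic theorem \cite{schreiber,SS}, the left side is the
supremum over ergodic $\mu$ of the $\mu$-almost sure limit of
$m(\tilde x,f^n\tilde x)/n$. This limit is $0$ when $\vartheta_\mu=0$.
Otherwise Theorem \ref{ggl}(i) gives
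$$m(\tilde x,f^n\tilde x)\le m(\ell(0),\ell(n\vartheta_\mu))+o(n)$$
for a lift $\ell$ of a leaf, so the limit is at most
$\vartheta_\mu\kappa(m)\le|f|\,\kappa(m)$.
\end{proof}

\begin{lemma}\label{rare}
For every $\epsilon>0$ there is a pants decomposition $A$ with
$\kappa(m_A)\le\epsilon$.
\end{lemma}

\begin{proof}
We may assume $\Lambda\ne\emptyset$. It carries finitely many ergodic
transverse measures up to scale. So there is a transverse measure
$\lambda_0$ on $\Lambda$ that dominates every transverse measure of
length $1$.

Along a Teichm\"uller ray that contracts $\lambda_0$, the extremal
length $\Ext(\lambda_0)$ tends to $0$. By Bers' theorem and
\cite{maskit}, every surface on this ray has a pants decomposition
whose curves have extremal length bounded in terms of the genus. The
inequality $i(c,\lambda_0)^2\le\Ext(c)\Ext(\lambda_0)$ \cite{minsky}
therefore gives a pants decomposition $A$ with
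$i(A,\lambda_0)\le\epsilon$. Realize it by geodesics in our fixed
metric.

For a leaf $\ell$, the quantity $m_A(\ell(0),\ell(t))$ is at most $2$
plus the number of transverse intersections of $\ell[0,t]$ with $A$.
Given a sequence of times $t\to\infty$, pass to a subsequence along
which the normalized length measures on these segments converge. The
limit is invariant under the geodesic flow, and defines a transverse
measure $\lambda$ on $\Lambda$ of length $1$. The unit vectors that are
tangent to $\Lambda$, based on $A$ and transverse to $A$ form a compact
set. So along this subsequence, the number of intersections divided by
$t$ has upper limit at most
$i(A,\lambda)\le i(A,\lambda_0)\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to show that $\|f^n\|=o(n)$ when $f$ has no crossing orbits.
Let $\epsilon>0$ and choose $A$ by Lemma \ref{rare}. For each pair of
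pants $P$ of $A$, Lemma \ref{simple} gives $\kappa(m_P)=0$. So
$\|\psi_P(f^n)\|=o(n)$ by Lemmas \ref{pants} and \ref{ergodic}. Lemmas
\ref{cut} and \ref{ergodic} now give
$$\lim_{n\to\infty}\frac{\|f^n\|}n\le
c_1\lim_{n\to\infty}\frac{|f^n|_{m_A}}n\le c_1|f|\,\epsilon.$$
Since $c_1$ does not depend on $A$, the limit is $0$.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{entropy}
If $\scl(f)=0$, then $\nu(f^n)=o(n)$ for every conjugation-invariant
norm $\nu$ on $G$. If $f$ has zero topological entropy, then
$\scl(f)=0$, so every homogeneous quasi-morphism on $G$ vanishes on $f$.
\end{cor}

\begin{proof}
The first statement follows from Theorem \ref{main} and Proposition
\ref{frag}(iv). Crossing orbits force positive entropy, by
Nielsen--Thurston theory or by \cite[Theorem E]{GGL}. This gives the
second.
\end{proof}

\begin{cor}\label{smooth}
An element of $\Diff_0^\infty(\Sigma)$ has positive stable commutator
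length in $\Diff_0^\infty(\Sigma)$ if and only if it has crossing
orbits.
\end{cor}

\begin{proof}
Passing to a subgroup does not decrease $\scl$, which gives one
direction. For the other, let $\varphi$ be a homogeneous quasi-morphism
on $\Diff_0^\infty(\Sigma)$. It vanishes on diffeomorphisms compactly
supported in an open disk, since these form a uniformly perfect group
\cite{BIP}. It is $C^0$-continuous \cite[Appendix]{BHW}, so it is
bounded on a $C^0$-neighborhood of the identity.

Write a diffeomorphism $g$ as a product of $\|g\|$ homeomorphisms
supported in disks. Approximate each factor by a diffeomorphism
supported in a slightly larger disk. Their product differs from $g$ by
a $C^0$-small diffeomorphism, so $|\varphi(g)|$ is at most a constant
times $\|g\|+1$. If $f$ has no crossing orbits, Theorem \ref{main} now
gives $\varphi(f)=0$. Since $\Diff_0^\infty(\Sigma)$ is perfect
\cite{thurston}, Bavard duality finishes the proof.
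\end{proof}

\begin{remark}
The spectral gap of \cite{BBF} has no analogue for $G$. The group is
connected and $\scl$ is continuous, so $\scl$ takes arbitrarily small
positive values. Continuity and Theorem \ref{main} also show that
having crossing orbits is a $C^0$-open condition.
\end{remark}

\section{Example: the torus}\label{s:torus}

Lemma \ref{compact} fails on the torus, and so do Theorems \ref{lox}
and \ref{main}. On $\R^2/\Z^2$ consider the shears
$$U(x,y)=(x+\sin2\pi y,\ y),\qquad V(x,y)=(x,\ y+\sin2\pi x),$$
and let $f=VU$. The points $(0,0)$, $(0,\frac14)$ and $(\frac14,0)$ are
fixed, with rotation vectors $(0,0)$, $(1,0)$ and $(0,1)$. So $f$ has
two fixed points whose loops cross. Its rotation set has nonempty
interior, so it is loxodromic on the fine curve graph of the torus
\cite[Theorem 1.3]{BHMMW}.

However, translation by $(\frac12,\frac12)$ conjugates each of $U$ and
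$V$ to its inverse. It therefore conjugates $f$ to $(UV)^{-1}$, which
is conjugate to $f^{-1}$. Hence $\scl(f)=0$. This translation is a flip
of the kind that Lemma \ref{noflip} excludes in higher genus.

\end{document}
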